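\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\Zhat}{{\widehat{\Z}}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\frakn}{\mathfrak{n}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
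\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{intheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Pointed curves and $2$-step nilpotent fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a curve of genus $g>1$ over a number field. A base point $x$ gives a Galois action on the largest $2$-step nilpotent quotient of the geometric fundamental group of $X$. We show that, for all but finitely many $x\in X(\Qbar)$, this action determines the pointed curve $(X,x)$. This is a Galois analogue of the pointed Torelli theorem of Hain and Pulte, and it needs no hypothesis on the Jacobian. We also show that the statement without base points is false: arbitrarily many non-isomorphic curves of genus $2$ can share their $2$-step nilpotent arithmetic fundamental group.
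\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, geometrically connected curve of genus $g>1$ over a number field $k$, and let $G_k$ be the absolute Galois group of $k$. Grothendieck conjectured that a hyperbolic curve can be recovered from the surjection $\pi_1(X)\to G_k$. This was proved by Nakamura for punctured lines \cite{Nakamura}, by Tamagawa for affine curves \cite{Tamagawa}, and by Mochizuki in general \cite{Mochizuki}. One can then ask how small a quotient of the geometric fundamental group $\Delta$ is enough. Mochizuki showed that $\Delta$ may be replaced by its pro-$p$ completion, and also by a solvable quotient of bounded derived length; see \cite{Yamaguchi} for recent solvable versions for affine curves. All of these quotients have infinite rank. At the other extreme, the abelianization of $\Delta$ is the Tate module of the Jacobian, which by Faltings's theorem \cite{Faltings} leaves finitely many possibilities for $X_\Qbar$.

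The first quotient beyond the abelianization is the $2$-step nilpotent one. For $x\in X(k)$ and $\Delta=\pi_1(X_\Qbar,x)$, put
\[
N(X,x)\coloneqq\Delta/\overline{[\Delta,[\Delta,\Delta]]},\qquad \Pi(X)\coloneqq\pi_1(X,x)/\overline{[\Delta,[\Delta,\Delta]]}=N(X,x)\rtimes G_k .
\]
In Hodge theory this amount of information suffices. Hain \cite{Hain} and Pulte \cite{Pulte} proved that the ring $\Z[\pi_1(X(\C),x)]/I^3$ with its mixed Hodge structure, where $I$ is the augmentation ideal, determines $X$. It also determines $(X,x)$, with at most two exceptional points $x$.

In this paper, we determine how much of the theorem of Hain and Pulte survives when the Hodge structure is replaced by the Galois action. Our main result is the following.

\begin{intheorem}[Pointed Torelli Theorem (Theorem~\ref{thm:torelli})]\label{thm:introA}
Let $X$ be a curve of genus $g>1$ over $\Qbar$. There is a finite set $\Sigma\subset X(\Qbar)$ with the following property. Let $x\in X(\Qbar)\setminus\Sigma$, let $(X_k,x)$ be a model of $(X,x)$ over a number field $k$, and let $(Y,y)$ be any pointed curve over $k$. If there is a $G_k$-equivariant isomorphism of profinite groups
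\[
N(X_k,x)\simeq N(Y,y),
\]
then $(X_k,x)$ and $(Y,y)$ are isomorphic over $k$.
\end{intheorem}

The set $\Sigma$ does not depend on $k$ or on $(Y,y)$. Nilpotency class $2$ is optimal, because the abelianization does not depend on $x$. Unlike the results quoted above, the theorem uses the base point as part of the data. Our second result shows that this is necessary, and that $\Sigma$ cannot always be empty.

\begin{intheorem}[Theorem~\ref{thm:example}]\label{thm:introB}
For every $M\ge1$ there are a number field $k$ and curves $X_1,\dots,X_M$ of genus $2$ over $k$, pairwise non-isomorphic over $\Qbar$, such that the groups $\Pi(X_1),\dots,\Pi(X_M)$ are isomorphic over $G_k$.
\end{intheorem}

So Grothendieck's conjecture is false for $2$-step nilpotent quotients, but its pointed form holds at almost every base point of every curve. We do not obtain an effective bound for $\#\Sigma$, and we do not know whether Theorem~\ref{thm:introB} has an analogue in large genus.

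The closest earlier work that we know of is by Hain and Matsumoto \cite{HainMatsumoto}. They express the Galois action on the $\ell$-adic version of $N(X,x)$ through the Ceresa cycle, and Lemma~\ref{lem:kummer} below is an integral form of the part of this relation that involves the base point. The difficulty in passing from there to a Torelli theorem is the following. An isomorphism of integral Hodge structures of Jacobians comes from an isomorphism of Jacobians, whereas an isomorphism of Tate modules only comes from an element of $\Hom(J_X,J_Y)\otimes\Zhat$. When $\End(J_X)=\Z$ this makes little difference, but Theorem~\ref{thm:introB} shows that in general the difference matters. We use the base point to show that the adelic homomorphism is algebraic on an abelian subvariety of $J_X$. The cases in which this subvariety is proper become problems of unlikely intersections. We solve them with a theorem of Habegger and Pila \cite{HabeggerPila} and with the equidistribution method of Szpiro, Ullmo, and Zhang \cite{SUZ}. We apply that method to real limits of line bundles, an idea that was used for unlikely intersections in \cite{BKS,DeMarcoMavraki}.

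\section{Overview and Set-up}\label{sec:overview}

We fix an embedding $\Qbar\subset\C$, and all number fields are subfields of $\Qbar$. A \defi{curve} is smooth, projective, and geometrically connected. Let $X$ be a curve of genus $g>1$. We write $J_X$ for its Jacobian, $\lambda_X$ for the principal polarization, and $T_X\coloneqq\varprojlim_n J_X[n](\Qbar)$ for the full Tate module, which is the abelianization of $N(X,x)$. A \defi{similitude} $T_X\to T_Y$ is an isomorphism that multiplies the Weil pairing by an element of $\Zhat^\times$.

\begin{definition}
For $x\in X(\Qbar)$ put
\[
\xi_x\coloneqq[(2g-2)x-K_X]\in J_X(\Qbar).
\]
Let $B_x\subset J_X$ be the identity component of the Zariski closure of $\Z\xi_x$. The \defi{defect} of $x$ is $g-\dim B_x$.
\end{definition}

The morphism $x\mapsto\xi_x$ is finite, and its image is not contained in a translate of a proper algebraic subgroup of $J_X$.

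\begin{definition}
Let $X$ be a curve of genus $g>1$ over $\Qbar$. A point $x\in X(\Qbar)$ is \defi{exceptional} if there are a number field $k$, a model $(X_k,x)$ of $(X,x)$, and a pointed curve $(Y,y)$ over $k$, such that $N(X_k,x)$ and $N(Y,y)$ are $G_k$-equivariantly isomorphic, but $(X,x)$ and $(Y_\Qbar,y)$ are not isomorphic.
\end{definition}

We have to show that there are finitely many exceptional points. From an isomorphism $N(X_k,x)\simeq N(Y,y)$ we will produce a homomorphism $B_x\to J_Y$ that respects the polarizations and sends a multiple of $\xi_x$ to the same multiple of $\xi_y$. The rest of the argument depends on the defect. In defect $0$ we can apply the classical Torelli theorem. The points of defect at least $2$ are finite in number by the following theorem.

\begin{theorem}[{\cite[Theorem~1.1]{HabeggerPila}}]\label{thm:HP}
Let $A$ be an abelian variety over $\Qbar$, and let $C\subset A$ be an irreducible closed subvariety of dimension $1$ that is not contained in a proper algebraic subgroup. Only finitely many points of $C(\Qbar)$ lie in an algebraic subgroup of codimension at least $2$.
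\end{theorem}

This leaves the points of defect $1$, of which there are infinitely many as soon as $J_X$ has an elliptic quotient. For these we study the pairs $(x,y)$ on the surface $X\times Y$. We will use the next observation twice.

\begin{lemma}\label{lem:translate}
For each nonzero $\tau\in J_X(\Qbar)$, there are finitely many pairs $(x,x')$ with $[x-x']=\tau$. In particular, if $f\colon J_X\to A$ is an isogeny, then $x\mapsto f(\xi_x)$ is birational onto its image.
\end{lemma}
\begin{proof}
Otherwise translation by $\tau$ preserves an Abel--Jacobi image of $X$. It then induces an automorphism of $X$ that has no fixed point and acts trivially on cohomology. This is impossible, because the Lefschetz number is $2-2g\neq0$. For the second claim, let $\tau$ run over the nonzero points in the kernel of $(2g-2)f$.
\end{proof}

\subsection{Structure of the paper}
In Section~\ref{sec:galois} we recover a fixed multiple of the Kummer class of $\xi_x$ from $N(X,x)$, and construct the homomorphism $B_x\to J_Y$. Section~\ref{sec:heights} contains two results on the heights given by pullbacks of the Poincar\'e bundle. We prove Theorem~\ref{thm:introA} in Section~\ref{sec:torelli}. In Section~\ref{sec:example} we compute $N(X,w)$ at a Weierstrass point of a curve of genus $2$, and construct the curves of Theorem~\ref{thm:introB}.

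\section{Understanding the Galois action}\label{sec:galois}

Throughout this section, $(X,x)$ is a pointed curve of genus $g>1$ over a number field $k$.

\subsection{The extension class}
Write $T=T_X$. Let $I$ be the augmentation ideal of $\Zhat[[\Delta]]$, and let $I^n$ denote the closure of its $n$th power. Triple commutators lie in $1+I^3$, so the ring $\Zhat[[\Delta]]/I^3$ depends functorially on the group $N(X,x)$. The standard presentation of a surface group gives
\[
I/I^2=T,\qquad I^2/I^3=W\coloneqq(T\otimes T)/\Zhat\theta,\qquad \theta=\sum_{i=1}^g(a_i\otimes b_i-b_i\otimes a_i),
\]
where $a_1,b_1,\dots,a_g,b_g$ is a symplectic basis. The line $\Zhat\theta$ is the kernel of the multiplication $T\otimes T\to I^2/I^3$. Hence every isomorphism $N(X,x)\to N(Y,y)$ induces a similitude $T_X\to T_Y$.

\begin{definition}
Let $e(X,x)\in H^1(G_k,\Hom(T,W))$ be the class of the extension of Galois modules
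\[
0\to W\to I/I^3\to T\to0 .
\]
\end{definition}

Define $\ad\colon T\to\Hom(T,W)$ by $\ad(t)(u)=t\otimes u-u\otimes t$. This map is defined on the standard symplectic lattice $\Z^{2g}$, is equivariant for $\GSp_{2g}$, and is injective because $g>1$. Representations of $\GSp_{2g}$ over $\Q$ are semisimple. We can therefore fix, depending only on $g$, an integer $m\geq1$ and a $\GSp_{2g}$-equivariant map $r$ defined over $\Z$ with $r\circ\ad=m$. We transport it to a map
\[
r\colon\Hom(T,W)\to T
\]
by any symplectic basis. By equivariance, the result does not depend on the basis and commutes with all similitudes. In particular it commutes with $G_k$.

Let $\kappa\colon J_X(k)\otimes\Zhat\to H^1(G_k,T)$ be the Kummer map. It is injective, since $J_X(k)\otimes\Zhat=\varprojlim J_X(k)/n$ by the Mordell--Weil theorem. As in \cite{HainMatsumoto}, we compare classes by working over the moduli stack.

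\begin{lemma}\label{lem:kummer}
We have $(2g-2)\,r(e(X,x))=\pm\, m\,\kappa(\xi_x)$ in $H^1(G_k,T)$, with a sign that does not depend on $k$ or on $(X,x)$.
\end{lemma}
\begin{proof}
Let $\calM_g$ and $\calM_{g,1}$ be the moduli stacks of curves and of pointed curves over $\Q$, with base points given by $X$ and $(X,x)$. There are exact sequences
\[
1\to\Delta\to\pi_1(\calM_{g,1})\to\pi_1(\calM_g)\to1,\qquad 1\to\widehat{\Mod}_g\to\pi_1(\calM_g)\to G_\Q\to1,
\]
where $\Mod_g$ is the mapping class group; see \cite{Oda,HainMatsumoto}. The pair $(X,x)$ gives a map $G_k\to\pi_1(\calM_{g,1})$, and the Galois action on $\Delta$ is conjugation through this map. So $e(X,x)$ is the pullback of the class $e$ of $I/I^3$ as an extension of $\pi_1(\calM_{g,1})$-modules. Likewise, $\kappa(\xi_x)$ is the pullback of the Kummer class $\kappa(\xi)$ of the section $\xi$ of the relative Jacobian over $\calM_{g,1}$.

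We restrict these two classes to $\Delta$, which acts trivially on $T$ and $W$. Let $\gamma\in\Delta$ have image $\bar\gamma\in T$. Conjugation by $\gamma$ acts on $I/I^3$ by $u\mapsto u+\ad(\bar\gamma)(\bar u)$, so $r(e)$ restricts to the homomorphism $\gamma\mapsto m\bar\gamma$. The class $\kappa(\xi)$ restricts, up to a sign fixed by conventions, to the map on fundamental groups induced by $\xi\colon X\to J_X$. This map is $\gamma\mapsto(2g-2)\bar\gamma$. Thus the two sides of the formula agree on $\Delta$, and their difference comes from $H^1(\pi_1(\calM_g),T)$.

The mapping class group has no nonzero invariants in $T$, so this last group injects into $H^1(\Mod_g,T)$. Since $\Mod_g$ is finitely presented, we have $H^1(\Mod_g,T)=H^1(\Mod_g,\Z^{2g})\otimes\Zhat$. Finally, $H^1(\Mod_g,\Z^{2g})=0$ by a theorem of Morita \cite{Morita}.
\end{proof}

\subsection{The homomorphism \texorpdfstring{$\psi$}{psi}}

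\begin{proposition}\label{prop:psi}
Let $(Y,y)$ be a pointed curve over $k$ with a $G_k$-equivariant isomorphism $N(X,x)\simeq N(Y,y)$. Then $Y$ has genus $g$, and the following hold.
\begin{enumerate}[(a)]
\item\label{item:finite} The curve $Y_\Qbar$ lies in a finite set of isomorphism classes that depends only on $X_\Qbar$.
\item\label{item:psi} There is a homomorphism $\psi\colon B_x\to J_Y$ such that
\begin{equation}\label{eq:psi}
\psi^*\lambda_Y=\lambda_X|_{B_x},\qquad \psi(ma\xi_x)=ma\xi_y\quad\text{for all $a\in\Z$ with $a\xi_x\in B_x$}.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
The isomorphism induces an equivariant similitude $\phi\colon T_X\to T_Y$, so the genera agree. By Faltings's theorem \cite{Faltings}, we have $\Hom_{G_k}(T_X,T_Y)=\Hom_k(J_X,J_Y)\otimes\Zhat$, and similarly with $X$ and $Y$ exchanged.

\ref{item:finite} For any $d>1$, a homomorphism $J_Y\to J_X$ that is congruent to $\phi^{-1}$ modulo $d$ is an isogeny of degree prime to $d$. So there are isogenies $f_1,f_2\colon J_Y\to J_X$ of coprime degrees. Multiplication by $\deg f_i$ factors through $f_i$, and hence $(f_1,f_2)\colon J_Y\to J_X^2$ has a left inverse. Over $\Qbar$, an abelian variety has finitely many direct factors up to isomorphism, and finitely many principal polarizations up to automorphisms \cite[Theorems~18.1 and~18.7]{Milne}. The claim now follows from Torelli's theorem.

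\ref{item:psi} The map $\phi$ carries $e(X,x)$ to $e(Y,y)$ and commutes with $r$. By Lemma~\ref{lem:kummer} and the injectivity of $\kappa$, we get
\begin{equation}\label{eq:adelic}
m\,\phi(\xi_x)=m\,\xi_y\quad\text{in }J_Y(k)\otimes\Zhat .
\end{equation}
Consider the $\Q$-linear map $\Hom_k(J_X,J_Y)\otimes\Q\to J_Y(k)\otimes\Q$ given by evaluation at $\xi_x$. Its kernel consists of the elements that vanish on $B_x$. By \eqref{eq:adelic}, the point $\xi_y$ lies in its image after tensoring with $\Q_\ell$, so $\xi_y$ is the image of some $f\in\Hom_k(J_X,J_Y)\otimes\Q$. For every prime $\ell$, the difference $\phi_\ell-f$ lies in the kernel tensored with $\Q_\ell$. Therefore $\psi\coloneqq f|_{B_x}$ equals $\phi_\ell|_{B_x}$ for all $\ell$. In particular $\psi$ is integral at every prime, so it is a homomorphism. The second identity of \eqref{eq:psi} now follows from \eqref{eq:adelic}.

For the first identity we may assume that $B_x\neq0$. As $\phi$ is a similitude, we have $\psi^*\lambda_Y=c_\ell\,\lambda_X|_{B_x}$ with $c_\ell\in\Z_\ell^\times$. So $c_\ell$ is a rational number that does not depend on $\ell$. It is positive because $\lambda_X$ and $\lambda_Y$ are polarizations, and it is a unit at every prime. Hence $c_\ell=1$.
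\end{proof}

\section{Heights from the Poincar\'e bundle}\label{sec:heights}

Let $(A,\lambda)$ be a principally polarized abelian variety over $\Qbar$, with Poincar\'e bundle $\calP$. The polarization gives a Hermitian metric on $\Lie A(\C)$ and a N\'eron--Tate pairing $\langle\cdot,\cdot\rangle$ on $A(\Qbar)\otimes\R$. Let $S_A\subset\End(A)\otimes\R$ be the subspace fixed by the Rosati involution. Its elements act on $\Lie A(\C)$ as Hermitian operators, and the trace $\tr s$, the operator norm $\|s\|$, and positivity all refer to this action.

A rational $s\in S_A$ defines a symmetric $\Q$-line bundle $L_s\coloneqq(\id,\lambda\circ s)^*\calP$, which is ample if $s$ is positive definite. Its canonical height is
\[
h_s(z)\coloneqq\langle sz,z\rangle,
\]
and the curvature $\omega_s$ of its canonical metric is a fixed positive multiple of the invariant $(1,1)$-form attached to the Hermitian operator $s$. Both $h_s$ and $\omega_s$ are linear in $s$, so they make sense for all $s\in S_A$. We write $h\coloneqq h_{\id}$. The operators $\|s\|\pm s$ are semipositive, so
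\begin{equation}\label{eq:norm}
|h_s(z)|\leq\|s\|\,h(z).
\end{equation}
The orthogonal projector onto an abelian subvariety of $A$ is a rational element of $S_A$.

\subsection{Points of positive defect}
The next lemma is the argument of Dem'janenko and Manin \cite[\S5.2]{Serre}.

\begin{lemma}\label{lem:bounded}
The function $h(\xi_x)$ is bounded on the set of points $x\in X(\Qbar)$ of positive defect.
\end{lemma}
\begin{proof}
Integrating $\omega_s$ in an orthonormal basis of $H^0(X,\Omega^1)$ shows that the degree of $\xi^*L_s$ is a constant multiple of $\tr s$. A height attached to a line bundle of degree $0$ on $X$ is $O(1+h(\xi_x)^{1/2})$ \cite[\S2.11]{Serre}. We apply this to a rational basis of the trace zero part of $S_{J_X}$, and obtain a constant $C$ such that
\[
\Big|h_s(\xi_x)-\frac{\tr s}{g}\,h(\xi_x)\Big|\leq C\,\|s\|\,\big(1+h(\xi_x)^{1/2}\big)
\]
for all $s\in S_{J_X}$ and all $x$. If $x$ has positive defect, let $s$ be the projector onto the orthogonal complement of $B_x$. Then $h_s(\xi_x)=0$, $\tr s\geq1$, and $\|s\|=1$, which bounds $h(\xi_x)$.
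\end{proof}

\subsection{Equidistribution}
A sequence of $\Qbar$-points of an irreducible variety is \defi{generic} if every proper closed subset contains only finitely many of its terms. We use Zhang's inequalities in the following form, with heights and intersection numbers normalized to be independent of the ground field.

\begin{theorem}[{\cite[Theorem~1.10]{Zhang}}]\label{thm:zhang}
Let $Z$ be a projective surface over a number field, and let $\overline L$ be an ample line bundle on $Z$ with a semipositive adelic metric. Every generic sequence $(z_n)$ satisfies
\[
\liminf_n h_{\overline L}(z_n)\geq\frac{\overline L^3}{3L^2}.
\]
If $h_{\overline L}\geq0$ on $Z(\Qbar)$, then $\overline L^3\geq0$.
\end{theorem}

Let $Z$ be a smooth irreducible projective surface with a finite morphism $\xi\colon Z\to A$. Choose a totally imaginary number field $k_0$ over which $Z$, $\xi$, $(A,\lambda)$, and all endomorphisms of $A$ are defined. For a function $\chi$ on $Z(\C)$ and $z\in Z(\Qbar)$, let $\av(\chi,z)$ be the average of $\chi$ over the $\Gal(\Qbar/k_0)$-orbit of $z$.

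\begin{proposition}\label{prop:equi}
Let $s\in S_A$ be semipositive, and suppose that $\omega\coloneqq\xi^*\omega_s$ is positive definite on a nonempty open set $U\subset Z(\C)$. Let $(z_n)$ be a generic sequence such that $h(\xi(z_n))$ is bounded and $h_s(\xi(z_n))\to0$. Then for every smooth real function $\chi$ with compact support in $U$,
\[
\lim_n\av(\chi,z_n)=\int\chi\,\omega^2\Big/\int\omega^2 .
\]
\end{proposition}
\begin{proof}
Choose rational $s_j\in S_A$ that tend to $s$, with $s_j-s$ positive definite. Let $\overline L_j$ be $\xi^*L_{s_j}$ with its canonical adelic metric, and let $\omega_j\geq\omega$ be its curvature. The $\Q$-line bundle $L_j$ is ample, and $\overline L_j^3\geq0$ by Theorem~\ref{thm:zhang}.

Multiply the metric by $e^{-\varepsilon\chi}$ at the place given by $k_0\subset\C$. The new curvature is at least $\omega+\varepsilon\,dd^c\chi$. So the metric stays semipositive for $|\varepsilon|\leq\varepsilon_0$, where $\varepsilon_0>0$ does not depend on $j$. Put $c=2/[k_0:\Q]$. The height of $z$ increases by $c\varepsilon\av(\chi,z)$, and the self-intersection increases by $3c\varepsilon\int\chi\,\omega_j^2+O(\varepsilon^2)$, uniformly in $j$. Theorem~\ref{thm:zhang} gives
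\[
\liminf_n\big(h_{s_j}(\xi(z_n))+c\varepsilon\av(\chi,z_n)\big)\geq c\varepsilon\,\frac{\int\chi\,\omega_j^2}{\int\omega_j^2}-O(\varepsilon^2).
\]
By \eqref{eq:norm}, we have $\limsup_nh_{s_j}(\xi(z_n))\leq\|s_j-s\|\sup_nh(\xi(z_n))$, which tends to $0$ with $j$. Letting $j\to\infty$, we get
\[
\liminf_n\varepsilon\av(\chi,z_n)\geq\varepsilon\,\frac{\int\chi\,\omega^2}{\int\omega^2}-O(\varepsilon^2).
\]
Now divide by $|\varepsilon|$ and let $\varepsilon$ tend to $0$ from each side.
\end{proof}

\section{The pointed Torelli theorem}\label{sec:torelli}

In this section $X$ is a curve of genus $g>1$ over $\Qbar$.

\begin{theorem}\label{thm:torelli}
Let $\Sigma\subset X(\Qbar)$ consist of the exceptional points and the fixed points of the nontrivial automorphisms of $X$. Then $\Sigma$ is finite. Let $x\notin\Sigma$, let $(X_k,x)$ be a model of $(X,x)$ over a number field $k$, and let $(Y,y)$ be a pointed curve over $k$. If $N(X_k,x)$ and $N(Y,y)$ are $G_k$-equivariantly isomorphic, then $(X_k,x)\simeq(Y,y)$ over $k$.
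\end{theorem}

We treat defects $0$ and $1$ separately, and then prove the theorem.

\begin{lemma}\label{lem:defect0}
There are finitely many exceptional points of defect $0$.
\end{lemma}
\begin{proof}
Let $x$ be such a point, and let $(Y,y)$ witness that it is exceptional. The map $\psi$ of Proposition~\ref{prop:psi} is an isomorphism $(J_X,\lambda_X)\to(J_Y,\lambda_Y)$. By Torelli's theorem, $\psi=\pm u_*$ for an isomorphism $u\colon X\to Y_\Qbar$, and we can take the sign to be $+$ if $X$ is hyperelliptic. Put $x'=u^{-1}(y)$. Then $x'\neq x$, because $(X,x)$ and $(Y_\Qbar,y)$ are not isomorphic. Taking $a=1$ in \eqref{eq:psi} gives $m\xi_{x'}=\pm m\xi_x$.

If the sign is $+$, then $[x-x']$ is a nonzero point killed by $m(2g-2)$, and Lemma~\ref{lem:translate} leaves finitely many choices for $x$. If the sign is $-$, then $m(2g-2)(x+x')\sim2mK_X$, so $x+x'$ lies in one of finitely many divisor classes. In this case $X$ is not hyperelliptic, so each of these classes contains at most one effective divisor.
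\end{proof}

\begin{definition}
Let $Y$ be a curve of genus $g$ over $\Qbar$. A pair $(x,y)\in X(\Qbar)\times Y(\Qbar)$ is \defi{linked} if $x$ has defect $1$ and there is a homomorphism $\psi\colon B_x\to J_Y$ satisfying \eqref{eq:psi}.
\end{definition}

Fix such a curve $Y$. Give $A\coloneqq J_X\times J_Y$ the product polarization, and let $\xi\colon X\times Y\to A$ be the finite morphism $(x,y)\mapsto(\xi_x,\xi_y)$. If $(x,y)$ is linked, then $\psi$ is an isometry on Lie algebras, and a nonzero multiple of $\xi(x,y)$ lies on the graph of $\psi$. This graph is an abelian subvariety of dimension $g-1$. Moreover $h(\xi_y)=h(\xi_x)>0$.

\begin{proposition}\label{prop:surface}
The linked pairs are not Zariski dense in $X\times Y$.
\end{proposition}
\begin{proof}
Suppose that they are dense. The surface $X\times Y$ has countably many proper closed subsets over $\Qbar$, so there is a generic sequence of linked pairs $z_n=(x_n,y_n)$. Let $\psi_n\colon B_n\to J_Y$ be the corresponding homomorphisms. By Lemma~\ref{lem:bounded}, the heights $h(\xi(z_n))=2h(\xi_{x_n})$ are bounded.

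Let $p_n,p_n',p_n''\in S_A$ be the orthogonal projectors onto the abelian subvarieties
\[
B_n^\perp\times0,\qquad 0\times\psi_n(B_n)^\perp,\qquad\{(b,-\psi_n(b))\mid b\in B_n\}.
\]
Since $\psi_n$ is an isometry, all three are orthogonal to the graph of $\psi_n$. So the three projectors kill $\xi(z_n)$ in $A(\Qbar)\otimes\R$.

Choose an orthonormal basis $\alpha_n,\beta_{1,n},\dots,\beta_{g-1,n}$ of the invariant holomorphic $1$-forms on $J_X$ such that $\alpha_n$ vanishes on $B_n$. Choose an orthonormal basis $\alpha_n',\beta'_{1,n},\dots,\beta'_{g-1,n}$ for $J_Y$ such that $\psi_n^*\alpha_n'=0$ and $\psi_n^*\beta'_{i,n}=\beta_{i,n}|_{B_n}$. Write $|\eta|^2\coloneqq\sqrt{-1}\,\eta\wedge\bar\eta$. Up to one common positive constant, the forms $\omega_s$ for $s=p_n$, $p_n'$, and $2p_n''$ are
\[
|\alpha_n|^2,\qquad|\alpha_n'|^2,\qquad\sum_i|\beta_{i,n}-\beta'_{i,n}|^2 .
\]
After passing to a subsequence, the two bases converge to orthonormal bases $\alpha,\beta_i$ and $\alpha',\beta_i'$. The projectors then converge to semipositive elements $p,p',p''\in S_A$. By \eqref{eq:norm},
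\[
h_p(\xi(z_n))=h_{p-p_n}(\xi(z_n))\longrightarrow0,
\]
and the same holds for $p'$ and $p''$.

From now on we use the same letters for the pullbacks of these forms by $\xi$. Let $U\subset X(\C)\times Y(\C)$ be the open set where neither $\alpha$ nor $\alpha'$ vanishes, and put $\gamma=\sum_i|\beta_i-\beta_i'|^2$. For $t,t'>0$ the form
\[
\omega_{t,t'}\coloneqq t|\alpha|^2+t'|\alpha'|^2+\gamma
\]
is positive definite on $U$. So Proposition~\ref{prop:equi} applies to $s=tp+t'p'+2p''$. The averages $\av(\chi,z_n)$ do not depend on $t$ and $t'$. Hence all of the volume forms
\[
\omega_{t,t'}^2=2tt'\,|\alpha|^2\wedge|\alpha'|^2+2t\,|\alpha|^2\wedge\sum_i|\beta_i'|^2+2t'\sum_i|\beta_i|^2\wedge|\alpha'|^2+\gamma^2
\]
are constant multiples of a single volume form on $U$. The same is then true of each coefficient of this polynomial in $t$ and $t'$. Comparing the coefficients of $tt'$ and $t$, we find that $\sum_i|\beta_i'/\alpha'|^2$ is a constant function on $Y(\C)$ away from the zeros of $\alpha'$. Its Laplacian vanishes, so each of the holomorphic functions $\beta_i'/\alpha'$ is constant. This contradicts the linear independence of $\alpha'$ and $\beta_1'$.
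\end{proof}

\begin{proposition}\label{prop:curve}
Let $Z\subset X\times Y$ be an irreducible closed subvariety of dimension $1$ that dominates $X$ and contains infinitely many linked pairs. Then $Z$ is the graph of an isomorphism $X\to Y$.
\end{proposition}
\begin{proof}
Let $H$ be the identity component of the smallest algebraic subgroup of $A$ that contains $\xi(Z)$. For a suitable $a\geq1$, the image $a\xi(Z)$ lies in $H$ and in no proper algebraic subgroup of $H$. Infinitely many of its points lie in algebraic subgroups of dimension $g-1$, so $\dim H\leq g$ by Theorem~\ref{thm:HP}. On the other hand, $H\to J_X$ is surjective because $Z$ dominates $X$. So $H\to J_X$ is an isogeny, and there are $b\geq1$ and $f\in\Hom(J_X,J_Y)$ with
\begin{equation}\label{eq:graph}
b\,\xi_y=f(\xi_x)\quad\text{for all }(x,y)\in Z(\Qbar).
\end{equation}
If $y$ were constant on $Z$, then $f=0$ and $\xi_y$ would be torsion, which does not happen for a linked pair. So $Z$ dominates $Y$, and $f$ is surjective, hence an isogeny.

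By \eqref{eq:graph}, the maps $x\mapsto f(\xi_x)$ and $y\mapsto b\,\xi_y$ have the same image in $J_Y$. By Lemma~\ref{lem:translate}, both are birational onto this image. They therefore define an isomorphism $u\colon X\to Y$, and \eqref{eq:graph} shows that $y=u(x)$ on a dense subset of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torelli}]
By Theorem~\ref{thm:HP} applied to the image of $x\mapsto\xi_x$, there are finitely many points of defect at least $2$. Exceptional points of defect $0$ are handled by Lemma~\ref{lem:defect0}.

Suppose that there are infinitely many exceptional points $x_n$ of defect $1$. By Proposition~\ref{prop:psi}\ref{item:finite}, we may assume that they are witnessed by pointed curves which over $\Qbar$ have the form $(Y,y_n)$ for a single curve $Y$. The pairs $(x_n,y_n)$ are linked by Proposition~\ref{prop:psi}\ref{item:psi}. By Proposition~\ref{prop:surface}, infinitely many of them lie on one irreducible $Z\subset X\times Y$ of dimension $1$, and $Z$ dominates $X$ because the $x_n$ are distinct. By Proposition~\ref{prop:curve}, we have $(X,x_n)\simeq(Y,y_n)$ for these $n$, a contradiction. Since $X$ has finitely many automorphisms, $\Sigma$ is finite.

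Now let $x\notin\Sigma$, and let $(X_k,x)$ and $(Y,y)$ be as in the statement. They are isomorphic over $\Qbar$, because $x$ is not exceptional. The isomorphism is unique, because $(X,x)$ has no nontrivial automorphism. So it is fixed by $G_k$ and descends to $k$.
\end{proof}

\begin{remark}
The theorem needs every prime. Let $g=2$, and replace $N(X,x)$ by its prime-to-$p$ part for one prime $p$. Suppose that $x,x'\in X(k)$ and that $[x-x']$ has $p$-power order. Its prime-to-$p$ Kummer class vanishes, so some prime-to-$p$ \'etale path from $x$ to $x'$ is Galois invariant modulo commutators. Commutators are central in $N(X,x)$, so this path gives an equivariant isomorphism of the prime-to-$p$ parts. The difference map $X\times X\to J_X$ is surjective and generically finite. Hence such pairs $(x,x')$ are Zariski dense as $k$ varies, and infinitely many points become exceptional.
\end{remark}

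\section{Examples in genus \texorpdfstring{$2$}{2}}\label{sec:example}

A Weierstrass point $w$ has $\xi_w=0$, so Proposition~\ref{prop:psi}\ref{item:psi} says nothing about it. We show that in genus $2$ the group $N(X,w)$ contains no more information than the Tate module with its pairing.

\subsection{The nilpotent group at a Weierstrass point}

\begin{proposition}\label{prop:weierstrass}
Let $X$ and $X'$ be curves of genus $2$ over a number field $k$, and let $w\in X(k)$ be a Weierstrass point. Let $\phi\colon T_X\to T_{X'}$ be a $G_k$-equivariant similitude. Then there are a Weierstrass point $w'\in X'(k)$ and a $G_k$-equivariant isomorphism $N(X,w)\to N(X',w')$ that induces $\phi$.
\end{proposition}
\begin{proof}
Let $w_1,\dots,w_6$ be the Weierstrass points of $X$. Recall that $J_X[2]$ is the group of their subsets of even size modulo complementation, and that the resulting map $S_6\to\Sp_4(\F_2)$ is an isomorphism. So $\phi$ modulo $2$ is induced by a unique bijection between the Weierstrass points of $X$ and those of $X'$. By uniqueness this bijection commutes with $G_k$. Let $w'\in X'(k)$ be the image of $w$.

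The group $N(X,w)$ is the product of its pro-$\ell$ parts $N_\ell$, and we treat one prime at a time. Let $T_\ell$ be the $\ell$-adic Tate module and let $V=T_\ell\otimes\Q_\ell$. The commutator subgroup of $N_\ell$ is the free $\Z_\ell$-module $C\coloneqq\bigwedge^2T_\ell/\Z_\ell\sum_ia_i\wedge b_i$. So $N_\ell$ is torsion free, and it embeds in the group $\exp\frakn$ of its Malcev Lie algebra $\frakn$ over $\Q_\ell$. The group law is $\exp(u)\exp(v)=\exp(u+v+\frac12[u,v])$.

The hyperelliptic involution $\iota$ fixes $w$, so it acts on $\frakn$ and commutes with $G_k$. It acts by $+1$ on $C\otimes\Q_\ell$ and by $-1$ on the quotient $V$. Its eigenspaces give a $G_k$-equivariant decomposition
\[
\frakn=V\oplus(C\otimes\Q_\ell),\qquad[t,t']=t\wedge t'\quad\text{for }t,t'\in V .
\]
The same holds for $(X',w')$. Hence $\phi\oplus\bigwedge^2\phi$ is an equivariant isomorphism of Lie algebras $\frakn\to\frakn'$. It remains to show that it carries $N_\ell$ onto $N'_\ell$.

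Put $R=T_\ell$ if $\ell$ is odd. If $\ell=2$, let $R\subset T_2$ be the preimage of $\{[w_i-w]\mid1\leq i\leq6\}\subset J_X[2]$. We claim that $\exp(R)\subset N_\ell$. Any $t\in T_\ell$ lifts to an element $n=\exp(t+c)$ of $N_\ell$ with $c\in C\otimes\Q_\ell$, and
\[
n\cdot\iota(n)^{-1}=\exp(t+c)\exp(t-c)=\exp(2t).
\]
So $\exp(2T_\ell)\subset N_\ell$, which proves the claim for odd $\ell$. For $\ell=2$, choose a path $\delta_i$ from $w$ to $w_i$ in $X(\C)$, and let $\gamma_i$ be the loop that follows $\delta_i$ and returns along $\iota(\delta_i)$. Then $\iota(\gamma_i)=\gamma_i^{-1}$, so $\gamma_i=\exp(t_i)$ for some $t_i\in T_2$. The integral of a holomorphic $1$-form along $\gamma_i$ is twice its integral along $\delta_i$, so $t_i$ reduces to $[w_i-w]$. For every $t\in T_2$ we have
\[
\exp(t_i+2t)=\exp(t_i)\exp(2t)\exp(-t_i\wedge t)\in N_2,
\]
and the claim follows.

The set $R$ generates $T_\ell$, so $N_\ell$ is generated by $\exp(R)$ and $\exp(C)$. By the choice of $w'$, our isomorphism carries $R$ and $C$ onto the corresponding sets for $(X',w')$.
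\end{proof}

\subsection{The curves}
We use the gluing construction of Frey and Kani \cite{FreyKani}, and change the gluing map by a different sign at different primes.

Let $E_1$ and $E_2$ be non-isogenous elliptic curves over $\Qbar$ without complex multiplication, and let $n>1$ be odd. Let $\sigma\colon E_1[n]\to E_2[n]$ be an isomorphism that inverts the Weil pairing. Its graph is a maximal isotropic subgroup of $(E_1\times E_2)[n]$. So $n$ times the product polarization descends to a principal polarization on
\[
A_\sigma\coloneqq(E_1\times E_2)/\operatorname{graph}(\sigma).
\]
The curves $E_1$ and $E_2$ embed in $A_\sigma$, and they are its only elliptic subgroups because they are not isogenous. They meet in $n^2>1$ points, so $A_\sigma$ is not a product of two elliptic curves. A principally polarized abelian surface over $\Qbar$ is either such a product or a Jacobian. Hence $A_\sigma$ is the Jacobian of a curve $X_\sigma$ of genus $2$.

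\begin{theorem}\label{thm:example}
Suppose that $n$ has $\nu$ distinct prime factors. Let $\varepsilon$ run over representatives of the $2^{\nu-1}$ square roots of $1$ in $\Z/n\Z$ up to sign. The curves $X_{\varepsilon\sigma}$ are pairwise non-isomorphic over $\Qbar$. They have models over a number field $k$, with rational Weierstrass points $w_\varepsilon$, such that the groups $N(X_{\varepsilon\sigma},w_\varepsilon)$ are $G_k$-equivariantly isomorphic. In particular, the groups $\Pi(X_{\varepsilon\sigma})$ are isomorphic over $G_k$.
\end{theorem}
\begin{proof}
The map $\varepsilon\sigma$ inverts the Weil pairing because $\varepsilon^2=1$. An isomorphism $A_{\varepsilon\sigma}\to A_{\varepsilon'\sigma}$ must preserve $E_1$ and $E_2$, and it acts on each of them by $\pm1$. This forces $\varepsilon'=\pm\varepsilon$, so the curves are pairwise non-isomorphic.

Choose $k$ over which the curves $E_1$, $E_2$, and $X_{\varepsilon\sigma}$, the Weierstrass points, and the isogenies from $E_1\times E_2$ to the Jacobians are all defined. The $\ell$-adic Tate module of $A_{\varepsilon\sigma}$ is then a lattice in $V_\ell E_1\oplus V_\ell E_2$, namely the preimage of the $\ell$-primary part of the graph of $\varepsilon\sigma$. Its Weil pairing is $n$ times the sum of the Weil pairings of $E_1$ and $E_2$.

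For $\ell\mid n$, let $\varepsilon_\ell\in\{\pm1\}$ be congruent to $\varepsilon$ modulo the $\ell$-part of $n$. For $\ell\nmid n$, let $\varepsilon_\ell=1$. The automorphism $(1,\varepsilon_\ell)$ of $V_\ell E_1\oplus V_\ell E_2$ commutes with $G_k$, preserves the pairing, and carries the lattice of $A_\sigma$ onto that of $A_{\varepsilon\sigma}$. Together these maps form an equivariant similitude $T_{X_\sigma}\to T_{X_{\varepsilon\sigma}}$. Proposition~\ref{prop:weierstrass} now gives the isomorphisms of the groups $N$, and taking semidirect products with $G_k$ gives those of the groups $\Pi$.
\end{proof}

\begin{example}
Let $E_1\colon y^2=x^3+x+1$ and $E_2\colon y^2=x^3-x+1$, with $j$-invariants $6912/31$ and $-6912/23$. These are not integers, so neither curve has complex multiplication. Only $E_2$ has potentially good reduction at $31$, so the curves are not isogenous. Take $n=15$, any $\sigma$ as above, and $\varepsilon=4$, so that $\varepsilon_3=1$ and $\varepsilon_5=-1$. Then $X_\sigma$ and $X_{4\sigma}$ are not isomorphic, but $\Pi(X_\sigma)\simeq\Pi(X_{4\sigma})$ over a suitable number field. All six Weierstrass points of $X_\sigma$ are exceptional, so the bound of two exceptional points in the theorem of Hain and Pulte does not carry over to Galois actions.
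\end{example}

\end{document}
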